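\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\nb}{\operatorname{nb}}
\newcommand{\spo}{\operatorname{sp}}
\newcommand{\om}{\operatorname{om}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{constr}{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Counting neighborly polytopes and oriented matroids]{The number of neighborly polytopes in odd dimension, and of neighborly oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
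For fixed odd $d\ge5$, we prove that the number of labeled simplicial neighborly $d$-polytopes with $n$ vertices lies between $(n!)^{\binom{d-1}{2}-o(1)}$ and $(n!)^{\binom d2+o(1)}$. The exponent was only known to lie between $d-2$ and $d^2$. For fixed corank $r=n-d-1$ and growing odd $d$, we show that the exponent lies between $(r-1)(r-2)$ and $(r-1)^2$. Both lower bounds come from perturbing points on a cuspidal curve.

In even dimension $d=2k$ we construct $2^{\binom{k+r}{k}/(kr+1)-1}$ neighborly oriented matroids. In fixed corank $r\geq 3$ their number is therefore $2^{\Theta(n^{r-1})}$, as for all oriented matroids. Almost all of them are non-realizable, both in that range and in every fixed even dimension $d\geq6$.
\end{abstract}

\maketitle

\section{Introduction}

A $d$-polytope is \emph{neighborly} when any $\lfloor d/2\rfloor$ of its vertices are the vertex set of a face, and the same definition applies to acyclic oriented matroids of rank $d+1$. Simplicial neighborly polytopes are the extremal cases of the Upper Bound Theorem~\cite{McM}. We write $\nb(n,d)$ for the number of their vertex-labeled combinatorial types with $n$ vertices, and $\spo(n,d)$ for the same count over all simplicial $d$-polytopes. The \emph{corank} is $r=n-d-1$.

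Shemer's sewing construction~\cite{She} showed that there are superexponentially many neighborly polytopes. With Gale sewing, Padrol~\cite{Pad} obtained
\[\nb(n,d)\ge (n!)^{\lfloor d/2\rfloor-o(1)}\]
for fixed $d$. Padrol, Philippe and Santos~\cite{PPS} raised the exponent to $d-2$ when $d$ is odd. In the other direction, Goodman and Pollack~\cite{GP} and Alon~\cite{Alo} proved
\[\spo(n,d)\le (n!)^{d^2+o(1)}.\]
These bounds leave open whether the exponent is linear or quadratic in $d$. Our main result determines it asymptotically in odd dimension.

\begin{mainthm}\label{thm:A}
For fixed odd $d\ge5$ and $n\to\infty$,
\[(n!)^{\binom{d-1}{2}-o(1)}\ \le\ \nb(n,d)\ \le\ \spo(n,d)\ \le\ (n!)^{\binom{d}{2}+o(1)}.\]
\end{mainthm}

Thus neighborly polytopes account for all but a fraction $2/d$ of the exponent in the number of simplicial polytopes. The lower exponent is $6$ for $d=5$ and $15$ for $d=7$, against $3$ and $5$ in~\cite{PPS}. For unlabeled types, subtract $1$.

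For polytopes with few vertices, the bound of~\cite{Pad} has exponent $r/2$. Here too the true exponent is quadratic.

\begin{mainthm}\label{thm:B}
Fix $r\ge3$, let $d\to\infty$ through odd values, and put $n=d+r+1$. Then
\[(n!)^{(r-1)(r-2)-o(1)}\ \le\ \nb(n,d)\ \le\ \spo(n,d)\ \le\ (n!)^{(r-1)^2+o(1)}.\]
\end{mainthm}

The upper bound here is the classical count of order types~\cite{GP,Alo}, applied to Gale diagrams.

Let $\om(n,d)$ be the number of neighborly oriented matroids of rank $d+1$ on $[n]$. For even $d$, the lower bounds in~\cite{Pad} for all of them, and for the non-realizable ones, have the same order as the bound for polytopes. There are in fact far more.

\begin{mainthm}\label{thm:C}
Let $k,r\geq1$, $d=2k$ and $n=d+r+1$. Then
\[\log_2\om(n,d)\ \ge\ \frac{1}{kr+1}\binom{k+r}{k}-1 .\]
Hence $\om(n,d)=2^{\Theta(n^{r-1})}$ for fixed $r\ge3$, and $\om(n,d)=2^{\Omega(n^{k-1})}$ for fixed $k\ge3$. In both ranges the proportion of realizable ones tends to zero.
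\end{mainthm}

For $r=3$, the lower bounds in Theorem~\ref{thm:B} and in the fixed-corank part of Theorem~\ref{thm:C} also follow from Kortenkamp's embedding theorem~\cite{Kor}. For fixed $k$, Novik and Zheng~\cite{NZ} constructed $2^{\Omega(n^{k-1})}$ neighborly \emph{spheres}. Theorem~\ref{thm:C} reaches the same number with face lattices of oriented matroids.

The proofs have three ingredients.
\begin{enumerate}
\item We start from a degenerate neighborly polytope whose non-simplicial facets correspond to sets of parameters with sum zero. Every small perturbation of it is neighborly, and its face lattice records the sign of one linear form for each of these facets (Section~\ref{sec:perturb}). Zero sums on a cubic are the classical source of collinear triples~\cite{BGS}, and refining many non-simplicial cells is how spheres are counted in~\cite{NSW}. Our refinements must all come from one perturbation.
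\item We show that these forms detect almost all $dn$ coordinates of the perturbation, and count their sign vectors (Section~\ref{sec:count}). Counting regions by vertices goes back to~\cite{GP}; see also~\cite[Appendix~A]{ACGG}.
\item For oriented matroids we use chirotopes that ignore every second argument (Section~\ref{sec:om}). They are signotopes~\cite{FW}. We count them by breaking the ties of a linear threshold, as in~\cite{BFS}, in the poset that underlies the squeezed spheres of~\cite{Kal,NZ}.
\end{enumerate}

\begin{remark}
We do not improve the lower bound for neighborly \emph{polytopes} of even dimension. The perturbations use in an essential way that the dimension is odd.
\end{remark}

The upper bound of Theorem~\ref{thm:A} is proved in Section~\ref{sec:upper}. One rank computation is postponed to Appendix~\ref{sec:app}. Sections~\ref{sec:upper} and~\ref{sec:om} can be read independently of Sections~\ref{sec:perturb} and~\ref{sec:count}.

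\section{Preliminaries}

Our references are~\cite{Gru} for polytopes and~\cite{OM} for oriented matroids. We use the following known facts.

\smallskip\noindent\textbf{Gale diagrams} (\cite{Gal}, \cite[Chapters 5 and 7]{Gru}). Let $k\geq1$. A family of $n$ vectors in $\RR^r$ is a Gale diagram of a $k$-neighborly $(n-r-1)$-polytope with $n$ vertices if and only if every open linear halfspace contains at least $k+1$ of them. Facets are the complements of positive circuits. The cyclic $2k$-polytope with parameter set $T$ has the Gale diagram $\sigma_t(1,t,\dots,t^{n-2k-2})$, $t\in T$, where the signs $\sigma_t$ alternate along $T$.

\smallskip\noindent\textbf{Regions} \cite{Zas}. A hyperplane arrangement has at least as many regions as vertices.

\smallskip\noindent\textbf{Schwartz--Zippel lemma} \cite{Sch}. A nonzero polynomial of degree $\Delta$ vanishes on at most a fraction $\Delta/\ell$ of any product of finite sets of size at least $\ell$.

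\smallskip\noindent\textbf{Sign patterns} \cite[Theorem 6.2.1]{Mat}. A list of $N\ge v\geq 2$ real polynomials of degree at most $\Delta$ in $v$ variables has at most $(50\Delta N/v)^v$ sign patterns in $\{-,0,+\}^N$.

\smallskip\noindent\textbf{Cuttings} \cite{CF,Mat2}. Given hyperplanes in $\RR^d$ with positive weights of total $W$, and $\rho\ge1$, one can cover $\RR^d$ by $O_d(\rho^d)$ closed, possibly unbounded, $d$-simplices such that the hyperplanes meeting the interior of any one of them have total weight at most $W/\rho$.

\smallskip\noindent\textbf{Oriented matroids.} An alternating sign map with no zeros on tuples of distinct elements is a chirotope if it satisfies the three-term Grassmann--Pl\"ucker relations \cite[Theorem 3.6.2]{OM}. An oriented matroid of rank $2k+1$ is neighborly if and only if every circuit has $k+1$ elements of each sign, and it is then determined by its face lattice~\cite{Stu}. For fixed $r\geq3$ there are $2^{O(n^{r-1})}$ uniform oriented matroids of rank $r$ on $[n]$, and $2^{O(n\log n)}$ realizable ones \cite[Section 7.4]{OM}, \cite{GP}.

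\section{Perturbing zero-sum sets}\label{sec:perturb}

\subsection{The curve}
For $h\ge3$ let
\[\gamma(t)=(t,t^2,\dots,t^{h-2},t^h)\in\RR^{h-1}.\]
Restriction to $\gamma$ identifies the affine functions on $\RR^{h-1}$ with the space $U$ of polynomials spanned by $1,x,\dots,x^{h-2},x^h$. We write $\langle f,\cdot\rangle$ for the linear part of $f\in U$. So $f$ takes the value $f(t)+\langle f,\delta\rangle$ at the point $\gamma(t)+\delta$, and $\langle f,\gamma'(t)\rangle=f'(t)$.

A \emph{zero-sum set} is a set $S$ of $h$ real numbers whose sum is zero. For such a set, $f_S=\prod_{s\in S}(x-s)$ belongs to $U$. Put $\lambda_s=1/f_S'(s)$. These numbers alternate in sign along $S$, and
\begin{equation}\label{eq:dep}
\sum_{s\in S}\lambda_s\,g(s)=0\qquad\text{for all }g\in U.
\end{equation}
Indeed, this is Lagrange interpolation when $\deg g\le h-2$, and it is trivial for $g=f_S$. Given a finite set $T\supseteq S$ and vectors $\delta=(\delta_t)_{t\in T}$ in $\RR^{h-1}$, define
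\[\Lambda_S(\delta)=\sum_{s\in S}\lambda_s\langle f_S,\delta_s\rangle .\]

\subsection{Perturbing the vertices}
Let $d=2k+1$ with $k\geq 1$, let $h=d+1$, and let $|T|=n\ge d+2$. Call a zero-sum set $S\subset T$ \emph{paired} if it is the union of $k+1$ pairs of consecutive elements of $T$.

\begin{lemma}\label{lem:primal}
Let $\mathcal S$ be a family of paired zero-sum sets, and suppose that $\Lambda_S(\delta)\ne0$ for all $S\in\mathcal S$. Then there is a simplicial neighborly $d$-polytope with vertices indexed by $T$ in which, for all $s\in S\in\mathcal S$,
\[S\setminus\{s\}\text{ is a facet}\iff\lambda_s\Lambda_S(\delta)>0 .\]
\end{lemma}

\begin{proof}
Take $p_t=\gamma(t)+\ep\delta_t$ with $\ep>0$ small. Dropping the last coordinate gives a small perturbation of the vertices of a cyclic $2k$-polytope. Any $k$ of the projected points form a face, so the same holds for the points $p_t$.

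Fix $s\in S\in\mathcal S$. The projections of the $2k+1$ points indexed by $S\setminus\{s\}$ are affinely independent, also for $\ep=0$, and $f_S$ is $O(\ep)$ at these points. Hence we can add to $f_S$ an affine function of the first $2k$ coordinates, with coefficients $O(\ep)$, to get an affine function $F$ vanishing at all of them. As $S$ is paired, $f_S$ is positive on $T\setminus S$, and so $F(p_t)>0$ for $t\notin S$. By~\eqref{eq:dep},
\[\lambda_sF(p_s)=\sum_{t\in S}\lambda_tF(p_t)=\ep\sum_{t\in S}\lambda_t\langle F,\delta_t\rangle=\ep\Lambda_S(\delta)+O(\ep^2).\]
The set $S\setminus\{s\}$ is a facet exactly when $F(p_s)>0$, which is the stated criterion. All the conditions used are open, so we may finally move the points into general position.
\end{proof}

\subsection{Perturbing the Gale diagram}
Now let $h=r\ge3$ and $|T|=n=2k+2+r$ with $k\ge1$, and choose signs $\sigma_t$ alternating along $T$. Call a zero-sum set $Z\subset T$ \emph{alternating} if the signs $\sigma_z$ also alternate along $Z$.

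\begin{lemma}\label{lem:dual}
Let $\mathcal Z$ be a family of alternating zero-sum sets. Then the number of sign vectors $(\operatorname{sign}\Lambda_Z(\delta))_{Z\in\mathcal Z}$ without zeros is at most $\nb(n,2k+1)$.
\end{lemma}

\begin{proof}
Consider the vectors $v_t=\sigma_t\,(1,\gamma(t)+\ep\delta_t)\in\RR^r$. For $\ep=0$ they are a coordinate projection of the Gale diagram of a cyclic $2k$-polytope. So every open halfspace contains at least $k+1$ of them, and by compactness this persists for small $\ep$. They therefore form a Gale diagram of a neighborly $(2k+1)$-polytope.

Let $Z\in\mathcal Z$ and fix $x\in T\setminus Z$. The numbers $\sigma_z\lambda_z$ have a common sign $\eta$. For $\ep=0$, the vectors $v_z$ with $z\in Z$ span the hyperplane defined by $f_Z$, which does not contain $v_x$, and $\sum|\lambda_z|v_z=0$. For small $\ep$, the unique dependence on $Z\cup\{x\}$ thus has the form
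\[\sum_{z\in Z}\bigl(|\lambda_z|+O(\ep)\bigr)v_z+\mu v_x=0,\qquad \mu=O(\ep).\]
Applying the linear functional given by $f_Z$ yields $\ep\eta\Lambda_Z(\delta)+\mu\sigma_xf_Z(x)=O(\ep^2)$. Hence $Z\cup\{x\}$ is a positive circuit if and only if $\eta\sigma_xf_Z(x)\Lambda_Z(\delta)<0$. This survives a final perturbation into general position, which makes the polytope simplicial. So different sign vectors give different labeled types.
\end{proof}

\section{Many neighborly polytopes}\label{sec:count}

\subsection{Many sign vectors}
We reserve a small fraction of the parameters as a reference, chosen so that each of the remaining ones lies in many zero-sum sets with reference parameters.

\begin{constr}\label{con:grid}
Fix integers $q\ge2$ and $Q>2q^2$. Let $m$ be large and put $L=\lfloor m/Q\rfloor$.
\begin{itemize}
\item For $1\le i<q$, let $I_i=\{(i-1)L+1,\dots,iL\}$.
\item Let $I_q$ be the set of multiples of $Q$ strictly between $q^2L$ and $2m$.
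\item For an integer $a$ with $m\le a<2m$, let $H_a=\{u\in\RR^q: u_1+\dots+u_q=a\}$.
\item Let $\Gamma_a$ be the set of $u\in H_a$ with $u_i\in I_i$ for $i<q$, and with $u_1\equiv a$ and $u_2\equiv\dots\equiv u_{q-1}\equiv0$ modulo $Q$.
\end{itemize}
\end{constr}

The sets $I_1,\dots,I_q$ are disjoint and come in increasing order. Their union $I$ has at most $(q+1)m/Q$ elements. If $u\in\Gamma_a$, then $u_q$ is a multiple of $Q$ and $2m>u_q\ge m-q^2L>q^2L$, so $u_q\in I_q$. In the coordinates $u_1,\dots,u_{q-1}$, the set $\Gamma_a$ is a product of $q-1$ sets of size at least $\lfloor L/Q\rfloor=\Omega(m)$.

\begin{lemma}\label{lem:count}
Let $A$ be a set of integers in $[m,2m)$. For $a\in A$ and $u\in\Gamma_a$, let
\[\ell_u(y,z)=\nu_a(u)\cdot y+\mu_u(z)\]
be a linear form in $y\in\RR^p$ and in a family $z=(z_v)_{v\in I}$ of vector variables. Suppose that:
\begin{enumerate}
\item[(i)] $\mu_u$ depends on $z_v$ if and only if $v\in\{u_1,\dots,u_q\}$;
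\item[(ii)] each $\nu_a\colon H_a\to\RR^p$ is a polynomial map of degree at most $\Delta$;
\item[(iii)] the vectors $\nu_a(u)$, for $a\in A$ and $u\in H_a$, span a space of dimension at least $D\geq 1$.
\end{enumerate}
Then, for $z$ outside a finite union of proper subspaces and for $m\ge m_0$, the forms $\ell_u(\cdot,z)$ take at least $c\,m^{(q-1)D}$ sign vectors without zeros. Here $m_0$ and $c>0$ depend only on $q,Q,p,\Delta$.
\end{lemma}

\begin{proof}
We may assume that the span in (iii) has dimension exactly $D\le p$, and we restrict $y$ to it. Choose $a_1,\dots,a_D\in A$, not necessarily distinct, such that $\det(\nu_{a_1}(u^1),\dots,\nu_{a_D}(u^D))$ is a nonzero polynomial on $\prod_j H_{a_j}$. For large $m$, the Schwartz--Zippel lemma shows that it is nonzero on at least half of $\prod_j\Gamma_{a_j}$. This gives $\Omega(m^{(q-1)D})$ tuples $(u^1,\dots,u^D)$, each defining a vertex of the arrangement of the hyperplanes $\ell_u(\cdot,z)=0$.

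Suppose that $\ell_u$, with $u\in\Gamma_a$, vanishes at such a vertex. Write $\nu_a(u)=\sum_jc_j\nu_{a_j}(u^j)$. Then the linear form $\mu_u-\sum_jc_j\mu_{u^j}$ vanishes at $z$. Only finitely many linear forms arise in this way, and they do not depend on $z$. We take $z$ outside the kernels of the nonzero ones, so this form is identically zero. By (i), $u_i\in\{u_i^1,\dots,u_i^D\}$ for every $i$.

Hence at most $D^q$ forms vanish at the vertex, and the vertex comes from at most $D^{qD}$ tuples. So there are $\Omega(m^{(q-1)D})$ vertices, and at least as many regions.
\end{proof}

\subsection{Fixed dimension}\label{sec:fixedd}
Let $d=2k+1$ with $k\ge2$. Fix $M\geq2$ and $Q>2k^2$, and apply Construction~\ref{con:grid} with
\[q=k,\qquad m=\left\lfloor\frac{n}{1+2(k+1)/Q}\right\rfloor.\]
Put $w_1=\dots=w_{k-1}=\frac13$ and $w_k=\frac14$. The parameter set $T$ consists of
\begin{itemize}
\item the \emph{reference} parameters $-v\pm w_i$, for $1\leq i\leq k$ and $v\in I_i$;
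\item the \emph{main} parameters $a+\frac12$, for the integers $m\le a<2m$;
\item enough parameters larger than $2m$ to make $|T|=n$.
\end{itemize}
Group the main parameters into $b=\lfloor m/M\rfloor$ \emph{blocks} of $M$ consecutive ones, ignoring any that remain. Whenever $t=a-\frac12$ and $t'=a+\frac12$ lie in the same block and $u\in\Gamma_a$, the set
\[S(u)=\{t,t'\}\cup\{-u_i\pm w_i: 1\le i\le k\}\]
is a paired zero-sum set. Let $\mathcal S$ be the family of all these sets.

For $u\in H_a$ put
\[g_u(x)=\prod_{i=1}^k\bigl((x+u_i)^2-w_i^2\bigr),\qquad f_u(x)=(x-t)(x-t')\,g_u(x)\in U.\]
Then $f_u'(t)=-g_u(t)$ and $f_u'(t')=g_u(t')$. For $u\in\Gamma_a$, multiply $\Lambda_{S(u)}$ by the positive number $g_u(t)g_u(t')$. The part of the result that involves main parameters is
\begin{equation}\label{eq:normal}
g_u(t)\,\langle f_u,\delta_{t'}\rangle-g_u(t')\,\langle f_u,\delta_t\rangle .
\end{equation}
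The next lemma says that these forms see almost every coordinate. It is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:rank}
For each block $B$, the forms~\eqref{eq:normal}, taken over all consecutive $t,t'\in B$ and all $u\in H_a$, span a space of dimension at least $dM-3$.
\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:A}]
Let $z_v$ be the pair of vectors $\delta_{-v\pm w_i}$, for $v\in I_i$. For a block $B$, let $y=(\delta_t)_{t\in B}$. Lemma~\ref{lem:count} applies to the rescaled forms of this block. Condition (i) holds because $f_S$ is not constant, (ii) holds with $\Delta=4k$, and (iii) is Lemma~\ref{lem:rank}.

Fix one $z$ that is admissible for all blocks. Different blocks have disjoint variables $y$. So the forms $\Lambda_S$ with $S\in\mathcal S$ take at least
\[R=\bigl(c\,m^{(k-1)(dM-3)}\bigr)^{b}\]
sign vectors without zeros. For each of them, Lemma~\ref{lem:primal} gives a simplicial neighborly polytope on $T$ whose facets determine that sign vector.

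Relabel these polytopes by all $n!$ bijections $T\to[n]$. We bound the number of bijections that can produce a given labeled polytope $P$. First choose the labels of the parameters outside the blocks, and of the first parameter in each block. There are at most $n^{\,n-(M-1)b}$ ways to do this.

Then go through each block from left to right. Suppose that $t$ has been labeled and that $t'$ comes next. Fix some $S=S(u)\in\mathcal S$ containing $t,t'$, and let $s_\pm=-u_1\pm w_1$. The numbers $\lambda_{s_+}$ and $\lambda_{s_-}$ have opposite signs, so one of the sets $S\setminus\{s_\pm\}$ is a facet. Hence the label of $t'$ completes one of two known $(d-1)$-sets to a facet of $P$. This leaves at most four choices.

The bijection and $P$ together determine the sign vector. Therefore
\[\nb(n,d)\ \ge\ \frac{n!\,R}{4^n\,n^{\,n-(M-1)b}},\]
and so
\[\liminf_{n\to\infty}\frac{\log\nb(n,d)}{\log n!}\ \ge\ \frac{(k-1)(d-3/M)+1-1/M}{1+2(k+1)/Q}.\]
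As $M,Q\to\infty$, the right side tends to $d(k-1)+1=\binom{d-1}{2}$.
\end{proof}

\subsection{Fixed corank}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Construction~\ref{con:grid} with $q=r-1$ and $m=\lfloor n/(2+2r/Q)\rfloor$. Put $w_0=\dots=w_q=\frac15$, except that $w_1=\frac25$ when $r$ is odd. Then $\sum_{i=0}^q(-1)^iw_i=0$.

Let $T$ contain the reference parameters $-v+\sigma w_i$ for $v\in I_i$, and the main parameters $a+\sigma w_0$ for $m\le a<2m$. In both cases $\sigma=\pm1$ is the sign given to the parameter. These signs alternate along $T$. Add parameters on the right, continuing the alternation, until $|T|=n$.

For a main parameter $t=a+\sigma w_0$ and $u\in\Gamma_a$, the set
\[Z=\{t\}\cup\{-u_i+(-1)^i\sigma w_i:1\le i\le q\}\]
is an alternating zero-sum set. Up to a nonzero factor, the part of $\Lambda_Z$ involving $\delta_t$ is $\langle f_Z,\delta_t\rangle$.

As $u$ ranges over $H_a$, the polynomial $f_Z/(x-t)$ ranges over all monic real-rooted polynomials of degree $r-1$ whose roots add up to $-t$. These span a space of dimension $r-1$. So the polynomials $f_Z$ span all affine functions vanishing at $\gamma(t)$, and their linear parts span the dual of $\RR^{r-1}$.

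Apply Lemma~\ref{lem:count} with $A=\{a\}$, $y=\delta_t$ and $D=r-1$ to each of the $2m$ main parameters, using one common $z$. By Lemma~\ref{lem:dual},
\[\nb(n,d)\ge\bigl(c\,m^{(r-2)(r-1)}\bigr)^{2m}.\]
Letting $n\to\infty$ and then $Q\to\infty$ gives the lower bound.

For the upper bound, normalize a generic Gale diagram so that all first coordinates are $\pm1$. The type is determined by these $n$ signs and by the signs of $\binom nr$ determinants in the other $(r-1)n$ coordinates. This gives at most $2^{O(n)}n^{(r-1)^2n}$ types.
\end{proof}

\section{An upper bound}\label{sec:upper}

The bound of~\cite{GP} counts the signs of all $\binom{n}{d+1}$ determinants. We show that, after recording a small amount of information, about $n^{\lfloor d/2\rfloor}$ signs suffice. The method combines random sampling~\cite{CS} with iterative reweighting~\cite{CW}. The following proposition completes the proof of Theorem~\ref{thm:A}.

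\begin{proposition}
For fixed $d\ge4$ and $k=\lfloor d/2\rfloor$, we have $\spo(n,d)\le(n!)^{dk+o(1)}$.
\end{proposition}

\begin{proof}
Realize the polytope with vertices $p_1,\dots,p_n$ in general position. We encode its type in three steps.

\emph{Step 1: a sample.} Let $s=\lceil n/\log n\rceil$. A random $s$-subset of the vertices misses a given set of more than $(d+2)\log^2n$ vertices with probability at most $n^{-d-2}$. At most $2n^d$ open halfspaces are bounded by hyperplanes spanned by vertices. Hence there is an $s$-subset $R$ such that at most $(d+2)\log^2n$ vertices lie beyond any one facet of $\conv R$.

Let $\cH$ be the set of facet-defining affine functions of $\conv R$. We write them as determinants, with signs chosen to make them nonnegative on $R$. By the Upper Bound Theorem, $N=|\cH|=O(n^k)$. Let $Y\subseteq\{-,0,+\}^{\cH}$ be the set of their sign vectors on $\RR^d$.

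Record the labels of $R$, the facets of $\conv R$, and $Y$. The set $Y$ is determined by the oriented matroid of the functions $\cH\cup\{1\}$. So, given the labels, the record is determined by the signs of $n^{O(1)}$ polynomials of bounded degree in $ds$ variables. There are $2^nn^{O(s)}=2^{O(n)}$ possible records.

\emph{Step 2: approximate positions.} A \emph{box} assigns to each $H\in\cH$ one of the symbols $\geq$, $\leq$ or ``?''. It \emph{contains} a sign vector if that vector satisfies the prescribed weak inequalities. Suppose that $\cH$ is given positive weights of total $W$. By the cutting theorem with $\rho=n$, the set $Y$ is covered by $O(n^d)$ boxes, in each of which the functions marked ``?'' have total weight at most $W/n$. The existence of such a cover depends only on $Y$ and the weights. We fix one cover in advance for each possible $Y$ and each weighting.

Start with all weights equal to $1$. For $i=1,\dots,n$, record a box of the current cover that contains the sign vector of $p_i$, and then double the weights of the functions it marks ``?''. There are $O(n^d)^n=(n!)^{d+o(1)}$ possible records. The final total weight is at most $N(1+1/n)^n\le eN$. So each $H$ is marked ``?'' at most $\log_2(eN)$ times.

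Let $C(H)$ consist of the $d$ vertices that define $H$, together with all vertices whose box marks $H$ with $\le$ or ``?''. This set is determined by the records and has $O(\log^2n)$ elements. Moreover, $H$ is strictly positive at all other vertices.

\emph{Step 3: the facets.} The affine functions that are nonnegative on $R$ form the cone over the polar of $\conv R$, and its rays are spanned by the elements of $\cH$. A pulling triangulation, which depends only on the recorded facets, divides it into at most $d!\,N$ simplicial cones. Each cone $\tau$ is generated by $d+1$ functions of $\cH$. Let $C(\tau)$ be the union of their sets $C(H)$. Every nonzero function in $\tau$ is strictly positive at the vertices outside $C(\tau)$.

For a $d$-set $G$ of vertices, let $g_G$ be the determinant function that vanishes on $G$. It follows that $G$ is a facet if and only if, for some $\tau$ with $G\subseteq C(\tau)$, one of $\pm g_G$ belongs to $\tau$ and is nonnegative on $C(\tau)$. By Cramer's rule, membership in $\tau$ is decided by the signs of $d+2$ polynomials of bounded degree in the coordinates.

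Thus the records determine a list of $O(n^k\log^{2d+2}n)$ polynomials of bounded degree in $dn$ variables whose signs determine the type. This list has at most $(n!)^{d(k-1)+o(1)}$ sign patterns. Multiplying the counts from the three steps gives the claim.
\end{proof}

\section{Many neighborly oriented matroids}\label{sec:om}

Let $n=2k+r+1$. Let $\mathcal P$ be the set of integer tuples $(y_1,\dots,y_k)$ with $y_1\ge2$, $y_k\le n-1$ and $y_{i+1}\ge y_i+2$, ordered componentwise.

\begin{constr}
Let $\phi\colon\mathcal P\to\{-1,+1\}$ be order preserving. For $x_0<x_1<\dots<x_{2k}$ in $[n]$ put
\[\chi_\phi(x_0,x_1,\dots,x_{2k})=\phi(x_1,x_3,\dots,x_{2k-1}),\]
and extend $\chi_\phi$ to an alternating map.
\end{constr}

\begin{proposition}\label{prop:om}
The map $\chi_\phi$ is the chirotope of a neighborly oriented matroid of rank $2k+1$.
\end{proposition}

\begin{proof}
Write $\chi=\chi_\phi$, and let $\chi[X]$ be its value on the set $X$ listed in increasing order. This value is order preserving in the sorted tuple $X$.

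Fix a sorted $(2k-1)$-tuple $F$. For $x<y$ outside $F$ put $\theta(x,y)=\chi[F\cup\{x,y\}]$, and let $\epsilon(x)=(-1)^{|\{f\in F\,:\,f>x\}|}$. Then
\[\chi(F,x,y)=\epsilon(x)\epsilon(y)\theta(x,y).\]
For $x<y<z$ we have $\theta(x,y)\le\theta(x,z)\le\theta(y,z)$. So the tournament that orients $xy$ according to $\theta(x,y)$ has no directed triangle. Hence there are real numbers $\xi_x$ with $\theta(x,y)=\operatorname{sign}(\xi_y-\xi_x)$ for $x<y$. The map $\chi(F,\cdot,\cdot)$ is then the chirotope of the planar vectors $\epsilon(x)(1,\xi_x)$. As $F$ is arbitrary, all three-term Grassmann--Pl\"ucker relations hold.

The circuit supported on $X=\{x_0<\dots<x_{2k+1}\}$ has sign $(-1)^i\chi[X\setminus\{x_i\}]$ at $x_i$. The sorted tuples $X\setminus\{x_{2j}\}$ and $X\setminus\{x_{2j+1}\}$ differ only in position $2j$, and $\chi$ ignores that position. So $x_{2j}$ and $x_{2j+1}$ have opposite signs for $0\le j\le k$. Every circuit therefore has $k+1$ elements of each sign.
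\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The numbers $y_i-2i$ form a nondecreasing sequence in $\{0,\dots,r\}$. So $|\mathcal P|=\binom{k+r}{k}$, and the sum $y_1+\dots+y_k$ takes $kr+1$ values. Some value $c$ is therefore taken by at least $\binom{k+r}{k}/(kr+1)$ tuples.

Let $\phi$ be $-1$ on tuples with sum less than $c$, let it be $+1$ on those with sum greater than $c$, and choose it arbitrarily on those with sum $c$. Each such $\phi$ is order preserving. Every tuple of $\mathcal P$ occurs as $(x_1,x_3,\dots,x_{2k-1})$, so $\chi_\phi$ determines $\phi$. An oriented matroid determines its chirotope up to sign, and Proposition~\ref{prop:om} gives the inequality.

The lower bound is $\Theta(n^{r-1})$ for fixed $r$ and $\Theta(n^{k-1})$ for fixed $k$. Neighborly oriented matroids of odd rank are uniform and their duals have rank $r$, which gives the matching upper bound for fixed $r\geq 3$. In both ranges only $2^{O(n\log n)}$ of them are realizable.
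\end{proof}

\begin{remark}
These oriented matroids have pairwise different face lattices by~\cite{Stu}. For fixed $k$, the Upper Bound Theorem for spheres gives $\om(n,2k)\le2^{O(n^k\log n)}$, so a gap remains in fixed rank.
\end{remark}

\begin{question}
Is $\log\om(n,2k)=n^{k-1+o(1)}$ for fixed $k\geq2$? Is the exponent of $n!$ in $\nb(n,d)$ asymptotic to $d^2/2$ for even $d$ as well?
\end{question}

\appendix
\section{Proof of Lemma~\ref{lem:rank}}\label{sec:app}

We keep the notation of Section~\ref{sec:fixedd}, with $t=a-\frac12$ and $t'=a+\frac12$.

\begin{lemma}\label{lem:span}
The polynomials $f_u$, for $u\in H_a$, span the space of all $f\in U$ with $f(t)=f(t')=0$.
\end{lemma}

\begin{proof}
That space has dimension $2k$. So it suffices to show that the $g_u$ span a space of dimension at least $2k$.

Suppose that $k\ge3$. The coefficient of $x^{2k-j}$ in $g_u$ has degree at most $j$ in $u$. Its homogeneous part of degree $j$ is $\sum_ie_ie_{j-i}$, where the $e_i$ are the elementary symmetric polynomials in $u$. For $j\ne1$ this sum has a term not involving $e_1$, because $j$ is a sum of two elements of $\{0,2,3,\dots,k\}$. Since $e_2,\dots,e_k$ are algebraically independent on the hyperplane $e_1=0$, the coefficient has degree exactly $j$ on $H_a$. So $2k$ of the coefficients are linearly independent functions on $H_a$, as required.

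For $k=2$, put $u_1=\frac a2+\zeta$, $u_2=\frac a2-\zeta$ and $\xi=x+\frac a2$. Then
\[g_u=(\xi^2-\zeta^2)^2-w_1^2(\xi-\zeta)^2-w_2^2(\xi+\zeta)^2+w_1^2w_2^2 .\]
Since $w_1^2\ne w_2^2$, the coefficients of $\zeta^4,\zeta,\zeta^2,1$ have degrees $0,1,2,4$ in $\xi$. They are therefore independent.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
We show that the common kernel of the forms has dimension at most $3$. Let $(\delta_t)_{t\in B}$ lie in it. For consecutive $t,t'\in B$,
\[g_u(t)\,\langle f_u,\delta_{t'}\rangle=g_u(t')\,\langle f_u,\delta_t\rangle\]
is an identity of polynomials on $H_a$.

The polynomials $g_u(t)$ and $g_u(t')$ are the products of the $2k$ nonconstant affine functions $u_i+t\pm w_i$ and $u_i+t'\pm w_i$, respectively. No factor of the first is proportional to a factor of the second. Indeed, factors with the same $i$ differ by one of the nonzero constants $1$ or $1\pm2w_i$. Factors with different $i$ have independent linear parts if $k\ge3$, and add up to a positive constant if $k=2$.

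So $g_u(t)$ divides $\langle f_u,\delta_t\rangle$, whose degree is at most $2k$. Hence there is a constant $c_a$ such that
\[\langle f_u,\delta_t\rangle=c_ag_u(t)=-c_af_u'(t),\qquad \langle f_u,\delta_{t'}\rangle=c_ag_u(t')=c_af_u'(t').\]
By Lemma~\ref{lem:span}, the vectors $\delta_t+c_a\gamma'(t)$ and $\delta_{t'}-c_a\gamma'(t')$ are annihilated by the linear part of every affine function that vanishes at $\gamma(t)$ and $\gamma(t')$. Both are therefore multiples of $\gamma(t')-\gamma(t)$.

Now let $t$ be neither the first nor the last element of $B$. The two pairs that contain $t$ give
\begin{align*}
\delta_t&\in\ \phantom{-}c_{t-1/2}\,\gamma'(t)+\RR\,\bigl(\gamma(t-1)-\gamma(t)\bigr),\\
\delta_t&\in\ -c_{t+1/2}\,\gamma'(t)+\RR\,\bigl(\gamma(t+1)-\gamma(t)\bigr).
\end{align*}
The tangent vector and the two chords are linearly independent, by Hermite interpolation with cubic polynomials, which all belong to $U$. It follows that $c_{t+1/2}=-c_{t-1/2}$ and $\delta_t=c_{t-1/2}\gamma'(t)$. Thus $(\delta_t)_{t\in B}$ is determined by one constant $c_a$ and by one chord coefficient at each end of the block.
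\end{proof}

\end{document}
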